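\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\var}{\operatorname{var}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Rigidity of KP solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The classification of the soliton solutions of the Kadomtsev-Petviashvili (KP)
equation by the totally non-negative Grassmannian assumes that the
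$\tau$-function is a Wronskian of sums of exponentials. We remove this
assumption. Consider a real global solution with uniform bounds which, outside a
region expanding at finite speed, is exponentially close to finitely many
non-parallel line-solitons in each of the half-planes $y>0$ and $y<0$. We prove
that it is exactly the soliton solution given by a point of a totally
non-negative Grassmannian. No smallness is required, and nothing is assumed about
the shape of the wave inside the region. It follows that the far field is always
described by a derangement, and that the steady patterns are superpositions of
line-solitons and Y-shaped solitons. In particular, there is no steady regular
reflection of this kind at or below the critical angle of Miles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The wave that Scott Russell followed along a canal in 1834 was remarkable because
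it did not disperse. For the Korteweg-de Vries (KdV) equation this property
characterizes the solitons. Rigidity theorems of this type were developed by
Martel and Merle \cite{MM}, and Friederich \cite{Fr} showed that sufficiently
regular non-dispersive solutions of the KdV equation are multi-solitons.

In two dimensions, long waves in shallow water are modelled by the KP (more
precisely KP-II) equation, whose solitons extend along lines. Miles \cite{Mi}
found that the formula for two crossing line-solitons becomes singular below a
critical angle, and that three line-solitons form a resonant Y-shape at that
angle. A general description of such patterns was obtained in \cite{BC,CK} and is
surveyed by Kodama in \cite{K}. One takes a Wronskian of $N$ sums of $M$ real
exponentials, that is, a point of the Grassmannian ${\rm Gr}(N,M)$. If the point
is totally non-negative, the solution decays exponentially away from finitely many
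rays, and the line-solitons along these rays are labeled by a derangement. Kodama
and Williams proved that total non-negativity is also necessary for regularity
\cite{KW1}, and they described the interaction patterns for large time \cite{KW2}.

These theorems classify the members of a given family of formulas. They do not say
whether the equation has other solutions with the same appearance. In the absence
of line-solitons, de Bouard and Martel \cite{dBM} excluded a class of
$L^2$-compact solutions, and Chen \cite{Ch} recently proved scattering for
localized data. In the presence of line-solitons, the closest work we know is that
of Alegr\'ia, Chen, Mu\~noz, Poblete and Tardy \cite{ACMPT}. They characterize
several soliton solutions, among solutions written through a profile and a phase,
by additional equations of heat, Airy and Wronskian type. The stability and inverse
scattering theories \cite{Miz1,Miz2,Po,Wu} concern perturbations of a soliton
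solution that is given in advance. For the KP-I equation, the lump type travelling
waves were classified by Liu, Wei and Yang \cite{LWY}.

The purpose of this paper is to prove the converse of the far-field theorem in
\cite{K}: \emph{a solution which is exponentially localized along finitely many
line-solitons for all time is a soliton solution from the totally non-negative
Grassmannian} (Theorem \ref{main}). The Wronskian form, the positivity and the
derangement thus become consequences of the equation and of the decay.

The paper is organized as follows:

In Section \ref{sec:KP}, we recall the soliton solutions, define localized
solutions and state the theorem.

In Section \ref{sec:wave}, we study the formal wave function of a localized
solution (see e.g. \cite{SW}). A weighted energy estimate in the spirit of Kato
\cite{Ka} shows that its expansion converges for large spectral parameter. This is
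where we use that the solution is localized for all time.

In Section \ref{sec:heat}, we study the heat operator whose potential is a
localized solution. We separate continuous and discrete modes, as Boiti,
Pempinelli and Pogrebkov did for exact soliton potentials \cite{BPP}. We also use
the analyticity of the solvability conditions, an idea which appears for the
linearized equation around a Y-soliton in \cite{Miz2}.

In Section \ref{sec:tau}, we continue the wave function to the whole spectral
plane and conclude that it is rational. This gives the Wronskian. We then remove
the line-solitons one at a time and count zeros to obtain total non-negativity.

In Section \ref{sec:CL}, we classify the far fields and the steady patterns of
localized solutions, and in Section \ref{sec:SWW} we apply the result to the
reflection of a solitary wave at a wall.

\section{The KP equation}\label{sec:KP}

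In this section, we fix the notation and state the main theorem. We take the KP
equation in the form
\begin{equation}\label{KP}
(4u_t+6uu_x+u_{xxx})_x+3u_{yy}=0,
\end{equation}
and write
\[
\theta(k)=kx+k^2y-k^3t,\qquad z=(x,y),\qquad |z|=|x|+|y|.
\]
The heat operator with potential $u$ and its transpose are
\[
H_u=\partial_y-\partial_x^2-u,\qquad H_u^\dagger=-\partial_y-\partial_x^2-u.
\]

\subsection{One line-soliton}
For real $a<b$ and $\varphi$, the $[a,b]$-soliton is
\[
U=2\omega_x,\qquad \omega=\partial_x\ln\tau_{[a,b]},\qquad
\tau_{[a,b]}=e^{\theta(a)}+e^{\theta(b)+\varphi}.
\]
Its crest is a line $x+(a+b)y-(a^2+ab+b^2)t={\rm const}$, and we call $a+b$ its
\emph{slope}. The function $\omega$ increases from $a$ to $b$ across the crest.
Put $\omega^*=a+b-\omega$. From
$\omega_y=(a+b)\omega_x=\omega_{xx}+2\omega\omega_x$, one obtains for all $k$
\begin{equation}\label{one}
H_U\big((k-\omega)e^{\theta(k)}\big)=0,\quad
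H_U^\dagger\big((k-\omega^*)e^{-\theta(k)}\big)=0,\quad
H_U^\dagger\big(1/\tau_{[a,b]}\big)=0.
\end{equation}

\subsection{Soliton solutions and ${\rm Gr}^+(N,M)$}
Let $k_1<\dots<k_M$, and let $A=(a_{ij})$ be a real $N\times M$ matrix of rank
$N$ with maximal minors $\Delta_I$. With $f_i=\sum_ja_{ij}e^{\theta(k_j)}$, the
soliton solution is $u_A=2\partial_x^2\ln\tau$, where
\[
\tau=\Wr(f_1,\dots,f_N)=\sum_I\tau_I,\qquad
\tau_I=\Delta_I\prod_{i<j\in I}(k_j-k_i)\prod_{i\in I}e^{\theta(k_i)}.
\]
The matrix is \emph{totally non-negative} (TNN) if all $\Delta_I\ge0$, and the
row spaces of such matrices form ${\rm Gr}^+(N,M)$. A set $I$ with
$\Delta_I\ne0$ is a \emph{basis}. The matrix is \emph{irreducible} if each index
belongs to some basis and is missing from another. Unless $u_A=0$, a TNN matrix
can be replaced by an irreducible one without changing $u_A$
\cite[Section 5.2]{K}.

Let $\var(\xi)$ be the number of sign changes of $\xi\in\R^M$, ignoring zeros. We
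shall use the theorem of Gantmacher and Krein (\cite{GK}, see also \cite{Kp}):
\emph{an $N$-dimensional subspace of $\R^M$ belongs to ${\rm Gr}^+(N,M)$ if and
only if $\var(\xi)\le N-1$ for all of its vectors $\xi$.}

\subsection{Localized solutions}
Let $\E_+$ and $\E_-$ be finite families of line-solitons, possibly empty, such
that the slopes within each family are distinct. We denote the data of a member
$s$ by $a_s,b_s,U_s,\omega_s$, and put $U_\pm=\sum_{s\in\E_\pm}U_s$.

\begin{Definition}\label{def}
A real smooth solution $u$ of \eqref{KP} on $\R^3$ is \emph{localized}, with
\emph{ends} $\E_\pm$, if the following hold.
\begin{itemize}
\item[(a)] There are $\delta,\Lambda>0$ such that $u-U_\pm$ and each of its
derivatives are $O(e^{\Lambda|t|-\delta|z|})$ for $\pm y\ge0$.
\item[(b)] The function $u$, each of its derivatives, and
$v:=-\int_x^\infty u_y\,dx'$ are bounded on $\R^3$.
\end{itemize}
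\end{Definition}

Given (b), condition (a) imposes nothing in the region
$|z|\le\Lambda|t|/\delta$, and the constants may be arbitrarily large. No relation
between $\E_+$ and $\E_-$ is assumed. We shall decrease $\delta$ and increase
$\Lambda$ finitely many times without comment. In particular, the distinctness of
the slopes gives
\begin{equation}\label{cross}
U_sU_{s'}=O(e^{\Lambda|t|-\delta|z|})\qquad
\text{for $s\ne s'$ in the same family.}
\end{equation}

\begin{Example}\label{converse}
Let $A$ be TNN, and suppose that along each ray in the $xy$-plane at most two
terms $\tau_I$ have the largest growth rate. This holds if the sums $k_i+k_j$ are
distinct, as is assumed in \cite{K}. Then $u_A$ is localized. Indeed, the
derivatives of $\ln\tau$ are cumulants of bounded random variables and
$v=2(\ln\tau)_{xy}$, which gives (b). In a cone around a given ray, $\tau$ is the
sum of its one or two dominant terms times $1+O(e^{\Lambda|t|-\delta|z|})$. The
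logarithm of the last factor and its derivatives are
$O(e^{\Lambda|t|-\delta|z|})$. Two dominant bases differ in one index by the
exchange property, so they give a line-soliton. Finitely many cones cover the
plane, and (a) follows.
\end{Example}

Our main result is that there are no localized solutions outside the Grassmannian
family.

\begin{Theorem}\label{main}
Let $u\not\equiv0$ be a localized solution of the KP equation. Then there are real
numbers $k_1<\dots<k_M$ and an irreducible TNN matrix $A$ such that $u=u_A$ on
$\R^3$.
\end{Theorem}

The proof occupies the next three sections, in which $u$ is a fixed localized
solution and $H=H_u$.

\section{The wave function}\label{sec:wave}

In this section, we construct the formal wave function of $u$, determine its far
field and prove that it converges.

Integrating \eqref{KP} from $x=+\infty$ gives
\[
4u_t+6uu_x+u_{xxx}+3v_y=0,\qquad v_x=u_y.
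\]
These equations say that $H$ commutes with $\partial_t+B$, where
\[
B=\partial_x^3+\tfrac32u\,\partial_x+\tfrac34(u_x+v).
\]
Integrating \eqref{KP} over the whole $x$-axis gives
$\partial_y^2\int u\,dx=0$. Since $\int u\,dx$ is bounded in $y$, it is
independent of $y$. Hence $v\to0$ also as $x\to-\infty$.

\subsection{The far field}
Define $\mu=\sum_{n\ge0}w_nk^{-n}$ by $w_0=1$ and
\begin{equation}\label{rec}
2\partial_xw_{n+1}=Hw_n,\qquad w_{n+1}\to0\quad\text{as }x\to+\infty.
\end{equation}
By induction, each $w_n$ with $n\ge1$ decays exponentially with its derivatives as
$x\to+\infty$. Equation \eqref{rec} means that $H(\mu e^{\theta(k)})=0$ as a
formal series.

We also have $(\partial_t+B)(\mu e^{\theta(k)})=0$. Indeed, the left side is
$\tilde\mu e^{\theta(k)}$ for a series $\tilde\mu$ whose coefficients vanish at
$x=+\infty$, and it is annihilated by $H$. The leading coefficient of $\tilde\mu$
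is therefore independent of $x$, so that $\tilde\mu=0$. Using \eqref{rec} to
eliminate $w_{n+2}$, we can write this equation as
\begin{equation}\label{time}
-\partial_tw_n=\partial_x^3w_n+\tfrac32(\partial_x^2+\partial_y)w_{n+1}
+\tfrac32u\,\partial_xw_n+\tfrac34(u_x+v)w_n.
\end{equation}

We compare $\mu$ with the products
\[
m_\pm=\prod_{s\in\E_\pm}\frac{k-\omega_s}{k-b_s}=\sum_{n\ge0}w_n^\pm k^{-n}.
\]
They tend to $1$ as $x\to+\infty$, and to
$S_\pm(k)=\prod_{s\in\E_\pm}(k-a_s)/(k-b_s)$ as $x\to-\infty$. Let $\cO_\pm$ be
the class of smooth functions which, together with each derivative, are
$O(e^{\Lambda|t|-\delta|z|})$ for $\pm y\ge0$.

\begin{Lemma}\label{far}
We have $S_+=S_-$, and $w_n-w_n^\pm\in\cO_\pm$ for all $n$, with $\delta$ and
$\Lambda$ independent of $n$.
\end{Lemma}

\begin{proof}
By \eqref{one}, $e^{-\theta(k)}H(m_\pm e^{\theta(k)})$ is the sum of
$-(u-U_\pm)m_\pm$ and of terms containing the $x$-derivatives of two different
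factors of $m_\pm$. Thus $Hw_n^\pm-2\partial_xw_{n+1}^\pm\in\cO_\pm$ by
\eqref{cross}.

Put $d_n=w_n-w_n^\pm$, and suppose that $d_n\in\cO_\pm$ for both signs. Then
$\ell_n=\lim_{x\to-\infty}w_n$ is a constant. By \eqref{rec} and Definition
\ref{def}(b), $\partial_xd_{n+1}\in\cO_\pm$. Letting $x\to-\infty$ in
\eqref{time}, we get
\[
\tfrac32\,\partial_y\ell_{n+1}=-\partial_t\ell_n=0.
\]
On the other hand, $\ell_{n+1}$ differs from the coefficient of $k^{-n-1}$ in
$S_\pm$ by $-\int\partial_xd_{n+1}\,dx$, which tends to $0$ as $y\to\pm\infty$.
Hence $\ell_{n+1}$ equals both of these coefficients. Therefore $d_{n+1}$
vanishes at both ends of the $x$-axis. Integrating $\partial_xd_{n+1}$ from the
nearer end gives $d_{n+1}\in\cO_\pm$.
\end{proof}

Now let $N=|\E_+|$, and define $p_n$ by
\[
Q(k)=\prod_{s\in\E_+}(k-b_s),\qquad Q(k)\mu=\sum_{n\ge-N}p_nk^{-n}.
\]
The $p_n$ satisfy the differential equations in \eqref{rec} and \eqref{time}. Our
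aim is to show that $p_n=0$ for $n\ge1$.

Since $Qm_+$ is a polynomial in $k$, we have $p_n\in\cO_+$ for $n\ge1$. The limits
of $Qm_-$ as $x\to\pm\infty$ are the polynomials $Q$ and $QS_-=QS_+$. Hence, if
$\sigma\ge1$ bounds the absolute values of all slopes, then $p_n$ with $n\ge1$ and
its derivatives are
\[
O\big(e^{\Lambda|t|}\min\{1,e^{-\delta(|x|-\sigma|y|)}\}\big)
\qquad\text{for }y\le0.
\]
Consequently these functions, multiplied by $e^{\alpha x+\beta y}$, have norm
$O(e^{\Lambda|t|})$ in $L^2(\R^2)$ for all $(\alpha,\beta)$ in the rectangle
\begin{equation}\label{rect}
|\alpha|\le\alpha_0:=\frac{\delta}{8\sigma},\qquad
\frac\delta4\le\beta\le\frac{3\delta}4.
\end{equation}

\subsection{Convergence}
The constants in these bounds depend on $n$. The time evolution controls this
dependence.

\begin{Proposition}\label{conv}
There are $C,R$ such that
$\|e^{\alpha x+\beta y}p_n(\cdot,0)\|_{L^2(\R^2)}\le CR^n$ for all $n\ge1$ and all
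$(\alpha,\beta)$ in \eqref{rect}.
\end{Proposition}

\begin{proof}
By convexity of the exponential it suffices to treat the four corners, where
$\alpha\ne0$. Put
\[
G=e^{\alpha x+\beta y}p_n,\quad F=e^{\alpha x+\beta y}p_{n+1},\quad
X=\partial_x-\alpha,\quad Y=\partial_y-\beta.
\]
Then
\begin{align}
2XF&=(Y-X^2-u)G,\label{e1}\\
-G_t&=X^3G+\tfrac32(X^2+Y)F+\tfrac32uXG+\tfrac34(u_x+v)G.\label{e2}
\end{align}
Norms and scalar products are taken in $L^2(\R^2)$. We write $\approx$ for
equality up to an error bounded by $C\|G\|(\|G\|+\|F\|)$, with $C$ independent of
$n$ and $t$.

Pairing \eqref{e1} with $G$ gives
\begin{equation}\label{e3}
\|G_x\|^2+2\langle G_x,F\rangle\approx0.
\end{equation}
In particular $\|G_x\|\le C(\|G\|+\|F\|)$. Next,
$\langle X^3G,G\rangle\approx3\alpha\|G_x\|^2$. The adjoints of $X$ and $Y$ are
$-X-2\alpha$ and $-Y-2\beta$, so \eqref{e1} gives
\begin{align*}
\langle(X^2+Y)F,G\rangle
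&\approx\langle F,(X^2-Y)G\rangle+4\alpha\langle F,G_x\rangle\\
&\approx-2\langle F,XF\rangle+4\alpha\langle F,G_x\rangle
=2\alpha\|F\|^2+4\alpha\langle F,G_x\rangle.
\end{align*}
Pairing \eqref{e2} with $G$ and using \eqref{e3}, we obtain
\begin{equation}\label{energy}
-\frac12\frac{d}{dt}\|G\|^2\approx
3\alpha\big(\|G_x\|^2+2\langle G_x,F\rangle+\|F\|^2\big)\approx3\alpha\|F\|^2.
\end{equation}

Let $\phi(t)=1/\cosh3\Lambda t$ and $I_n=\int_\R\phi\|G\|^2dt$, which is finite.
Multiply \eqref{energy} by $\phi$ and integrate over $\R$. Since
$|\phi'|\le3\Lambda\phi$, we get, for either sign of $\alpha$,
\[
3\alpha_0I_{n+1}\le C\big(I_n+\sqrt{I_nI_{n+1}}\big).
\]
Thus $I_{n+1}\le R^2I_n$ with $R$ independent of $n$. Finally \eqref{energy} gives
\[
\|G(0)\|^2\le\int_\R\big|(\phi\|G\|^2)_t\big|\,dt\le C(I_n+I_{n+1}).\qedhere
\]
\end{proof}

At $t=0$, the series $\nu(k)=\sum_{n\ge1}p_nk^{-n}$ therefore converges for
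$|k|>R$ in each of the weighted spaces \eqref{rect}. By \eqref{rec},
\begin{equation}\label{nu}
H\big(\nu(k)e^{\theta(k)}\big)=re^{\theta(k)},\qquad r:=-2\partial_xp_1.
\end{equation}
The function $r$ does not depend on $k$.

\section{The heat operator with line-soliton ends}\label{sec:heat}

In this section, we study the equation $H\Psi=f$ at $t=0$ in exponentially
weighted spaces. Fix an interval $J=[c_-,c_+]$, $c_-<c_+$, which contains none of
the numbers $a_s,b_s$, and put $q_*=\min_{c\in J}c^2$. Define
\[
|\Psi|_c=\|e^{-cx}\Psi(\cdot,y)\|_{L^2(\R)},\qquad
\|\Psi\|_q^2=\int e^{-2qy}\big(|\Psi|_{c_-}^2+|\Psi|_{c_+}^2\big)\,dy.
\]
For a non-empty open interval $I\subset(-\infty,q_*)$, let $X(I)$ be the
Fr\'echet space of functions with $\|\Psi\|_q<\infty$ for all $q\in I$. If $\Psi$
and $H\Psi$ belong to $X(I)$, then so do $\Psi_x,\Psi_{xx},\Psi_y$, as one sees by
Fourier transform. Constants in this section may depend on $J$, but they are
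uniform in $c\in J$.

\subsection{Continuous and discrete modes}
Let $\chi(y)$ be smooth, with $\chi=1$ for $y\ge1$ and $\chi=0$ for $y\le-1$. Put
\[
m^*_\pm=\prod_{s\in\E_\pm}\frac{\lambda-\omega_s^*}{\lambda-a_s},\qquad
m^*=\chi m_+^*+(1-\chi)m_-^*,\qquad
\rho=e^{\theta(\lambda)}H^\dagger\big(m^*e^{-\theta(\lambda)}\big).
\]
The functions $m^*$ and $\rho$ are rational in $\lambda$ and bounded at
$\lambda=\infty$, with poles among the $a_s$. In their partial fraction
expansions, the coefficients of $m^*$ are bounded and those of $\rho$ are
$O(e^{-\delta|z|})$. For $|y|\ge1$, the last claim follows from \eqref{one} and
\eqref{cross} as in Lemma \ref{far}. For $|y|\le1$, we use in addition that
$m_+^*$ and $m_-^*$ have the same limits $1$ and $1/S_\pm(\lambda)$ as
$x\to+\infty$ and $x\to-\infty$.

The continuous modes of $\Psi$ are
\[
T(\lambda,y)=\int\Psi\,m^*e^{-\lambda x}\,dx,\qquad\Re\lambda\in J.
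\]
There is also one discrete mode for each end $s\in\E_\pm$ with
$J\subset(a_s,b_s)$. Let $x=x_s(y)$ be its crest, and for $c\in J$ put
\[
h_s=\frac{e^{(c-a_s)(x-x_s(y))}}{1+e^{(b_s-a_s)(x-x_s(y))}},\qquad
\zeta_s(y)=\chi(\pm y)\int e^{-cx}\Psi\,h_s\,dx.
\]
The function $h_s$ decays exponentially on both sides of the crest. Hence we can
fix $\gamma\in(0,\delta]$ such that
\begin{equation}\label{gam}
h_s^{1/2}|u-U_s|\le Ce^{-\gamma|z|}\quad(\pm y\ge-1),\qquad
h_s^{1/2}\le Ce^{-\gamma|z|}\quad(|y|\le1).
\end{equation}

\begin{Lemma}\label{coer}
For all $y\in\R$ and $c\in J$,
\[
|\Psi|_c\le C\Big(\|T(c+i\,\cdot,y)\|_{L^2(\R)}+\sum_s|\zeta_s(y)|
+|e^{-\gamma|z|}\Psi|_c\Big).
\]
\end{Lemma}

\begin{proof}
Put $g=e^{-cx}\Psi(\cdot,y)$, and write
$m^*=1+\sum m_{a,j}(z)(\lambda-a)^{-j}$. Then $T(c+i\,\cdot,y)$ is the Fourier
transform of
\[
\cT g=g+\sum(\partial_x+c-a)^{-j}(m_{a,j}\,g).
\]
The operators $(\partial_x+c-a)^{-j}$ have exponentially decaying convolution
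kernels. Thus $\|[\cT,\phi]\|\le C\|\phi'\|_\infty$ on $L^2(\R)$ for any cut-off
function $\phi$.

For the single factor $(\lambda-\omega_s^*)/(\lambda-a_s)$, the corresponding
operator is
\[
\cT_s=(\partial_x+c-a_s)^{-1}(\partial_x+c-\omega_s^*).
\]
It is Fredholm on $L^2(\R)$, because $c-\omega_s^*$ has the non-zero limits
$c-b_s$ and $c-a_s$ at $x=-\infty$ and $x=+\infty$. Its kernel is trivial unless
$a_s<c<b_s$. In that case the kernel is spanned by the positive function
$e^{(a_s+b_s-c)x}/\tau_{[a_s,b_s]}$, which is not orthogonal to $h_s$. Therefore
\begin{equation}\label{single}
\|g\|\le C\big(\|\cT_sg\|+|\langle g,h_s\rangle|\big),
\end{equation}
where the last term is omitted if $c\notin(a_s,b_s)$. The constant is uniform in
$y$ by translation invariance.

Let $\pm y$ be large. If $\E_\pm$ is empty then $\cT=1$. Otherwise, choose a
partition of unity $(\phi_s)_{s\in\E_\pm}$ on the $x$-axis with
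$|\phi_s'|\le C/|y|$, such that the support of $\phi_s$ is an interval at distance
at least $\epsilon|y|$ from the other crests, for a fixed $\epsilon>0$. On this
support, every other factor of $m^*$ is exponentially close to $1$ or to
$(\lambda-b_{s'})/(\lambda-a_{s'})$. These multipliers are bounded below for
$\Re\lambda\in J$. Hence
\[
\|\cT_s(\phi_sg)\|\le C\|\cT g\|+C|y|^{-1}\|g\|.
\]
Also $\langle\phi_sg,h_s\rangle=\zeta_s(y)+O(|y|^{-1}\|g\|)$. We apply
\eqref{single} to each $\phi_sg$, sum over $s$, and absorb the errors. This proves
the lemma for $|y|\ge y_0$, with $y_0$ large.

For $|y|\le y_0$, we use three cut-offs, supported in $x\le-L$, $|x|\le2L$ and
$x\ge L$, with derivatives $O(1/L)$. On the outer supports $m^*$ is close to
$1/S_\pm(\lambda)$ and to $1$. For large $L$, the same argument gives
$\|g\|\le C\|\cT g\|+C\|g\|_{L^2(|x|\le2L)}$.
\end{proof}

\subsection{Propagation of decay}
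The next proposition shows that the growth rate $q$ of a solution can be moved
freely below $q_*$.

\begin{Proposition}\label{heat}
Let $I_0\subset I\subset(-\infty,q_*)$ be non-empty open intervals.
\begin{itemize}
\item[(a)] If $\Psi\in X(I_0)$ and $f=H\Psi\in X(I)$, then $\Psi\in X(I)$.
Moreover, if $\eta>0$ and $q\pm\eta\in I$, then
\begin{equation}\label{apriori}
\|\Psi\|_q\le C\sum_\pm\big(\|f\|_{q\pm\eta}
+\|e^{-\gamma|z|}\Psi\|_{q\pm\eta}\big),
\end{equation}
where $C$ depends on $\eta$ but not on $q$ or $I$.
\item[(b)] If $\Psi\in X(I)$ and $H\Psi=0$, then $\Psi=0$.
\item[(c)] The operator $H$ on $X(I)$ has closed range, and its inverse is
continuous on the range.
\end{itemize}
\end{Proposition}

\begin{proof}
(a) Put $F=|f|+e^{-\gamma|z|}|\Psi|$. Then $F\in X(I_1)$, where
$I_1=I\cap(I_0+(-\gamma,\gamma))$. Let $c=\Re\lambda$ be an interior point of $J$.
Integration by parts gives
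\[
(\partial_y-\lambda^2)T=g,\qquad
g(\lambda,y)=\int(fm^*-\Psi\rho)\,e^{-\lambda x}\,dx.
\]
By Plancherel's theorem, $\|g(c+i\,\cdot,y)\|_{L^2}\le C|F|_c$. Moreover $g$ is
holomorphic in $\lambda$, and
$|g(\lambda,y)|\le C(|F|_{c_-}+|F|_{c_+})$ locally uniformly in $\lambda$.
Consider
\[
T^-=\int_{-\infty}^ye^{\lambda^2(y-y')}g(\lambda,y')\,dy',\qquad
T^+=-\int_y^\infty e^{\lambda^2(y-y')}g(\lambda,y')\,dy'.
\]
Since $e^{-qy}T\in L^2(dy)$ for $q\in I_0$, we have $T=T^-$ if
$\Re\lambda^2<\sup I_0$, and $T=T^+$ if $\Re\lambda^2>\inf I_0$. Hence
\[
\Gamma(\lambda)=\int_\R e^{-\lambda^2y}g(\lambda,y)\,dy
\]
vanishes when $\Re\lambda^2\in I_0$.

The function $\Gamma$ is holomorphic on the set
$\{c_-<\Re\lambda<c_+,\ \Re\lambda^2\in I_1\}$. Because $I_1$ lies below $q_*$,
this set has one component in the upper and one in the lower half-plane, each
mapped homeomorphically onto $(c_-,c_+)\times I_1$ by
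$(\Re\lambda,\Re\lambda^2)$. Both contain an open set on which $\Gamma=0$, so
$\Gamma$ vanishes identically. Thus $T=T^-$ whenever $\Re\lambda^2<\sup I_1$, and
$T=T^+$ whenever $\Re\lambda^2>\inf I_1$.

Now let $q\pm\eta\in I_1$. If $|\Re\lambda^2-q|\ge\eta/2$, we apply Young's
inequality to $T^-$ or $T^+$ with the weight $e^{-qy}$. Otherwise we use $T^-$
with the weight $e^{-(q+\eta)y}$ to bound $T$ on $y<0$, and $T^+$ with the weight
$e^{-(q-\eta)y}$ to bound it on $y>0$. Integrating over ${\rm Im}\,\lambda$, we
obtain
\begin{equation}\label{Test}
\int e^{-2qy}\|T(c+i\,\cdot,y)\|_{L^2}^2\,dy\le
C\eta^{-2}\sum_\pm\|F\|_{q\pm\eta}^2.
\end{equation}

For the discrete modes, note that $e^{-cx}h_s$ is a constant multiple of
$e^{q_sy}/\tau_{[a_s,b_s]}$, where
\[
q_s=c^2+(c-a_s)(b_s-c).
\]
By the last identity in \eqref{one},
\[
(\partial_y-q_s)\int e^{-cx}\Psi h_s\,dx
=\int e^{-cx}\big(f+(u-U_s)\Psi\big)h_s\,dx.
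\]
Together with \eqref{gam}, this gives $|\zeta_s'-q_s\zeta_s|\le C|F|_c$. The
number $q_s-q_*$ has a positive lower bound, and $e^{-q_0y}\zeta_s\in L^2$ for
$q_0\in I_0$. So $\zeta_s$ is obtained by integrating from $y=+\infty$, and
$\|e^{-qy}\zeta_s\|_{L^2}\le C\|F\|_q$ for $q\in I_1$.

We insert this bound and \eqref{Test} into Lemma \ref{coer}, and let
$c\to c_\pm$ using Fatou's lemma. This proves \eqref{apriori} for
$q\pm\eta\in I_1$, so that $\Psi\in X(I_1)$. Each repetition of the argument
enlarges the interval by $\gamma$ inside $I$, and (a) follows.

(b) By (a), $\Psi\in X((-\infty,q_*))$. Taking $\eta=\gamma/2$ in
\eqref{apriori}, we get $\|\Psi\|_q\le C\|e^{-\gamma|y|/2}\Psi\|_q$ uniformly as
$q\to-\infty$. Choose $y_1$ with $Ce^{-\gamma y_1/2}\le\frac12$. Then
\[
\|1_{y>y_1}\Psi\|_q\le2C\|1_{y\le y_1}\Psi\|_q=O(e^{-qy_1})
\qquad\text{as }q\to-\infty.
\]
Hence $\Psi=0$ for $y>y_1$. The function $e^{-cx}\Psi$ is an $L^2$ solution of a
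heat equation with bounded lower order coefficients, so it vanishes identically by
backward uniqueness \cite{LM}.

(c) Let $\Psi_n\in X(I)$ and $H\Psi_n\to f$ in $X(I)$. Fix $q_0\in I$, and put
$M_n=\|e^{-\gamma|z|/2}\Psi_n\|_{q_0}$. By \eqref{apriori}, we have
$\|\Psi_n\|_q\le C(1+M_n)$ for $q$ in a small interval $I_0$ around $q_0$.

Suppose that $M_n\to\infty$ along a subsequence. By interior parabolic regularity,
a further subsequence of $\Psi_n/M_n$ converges in $L^2_{\rm loc}$. Because of the
factor $e^{-\gamma|z|/2}$, it also converges in the norm defining $M_n$. The limit
is a non-zero solution of $H\Psi=0$ in $X(I_0)$, contrary to (b).

Thus $M_n$ is bounded, and a subsequence of $\Psi_n$ converges to some
$\Psi\in X(I_0)$ with $H\Psi=f$. By (a), $\Psi\in X(I)$. The continuity of the
inverse follows from (b) and the open mapping theorem.
\end{proof}

\section{The $\tau$-function as a point of ${\rm Gr}^+(N,M)$}\label{sec:tau}

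In this section, we complete the proof of Theorem \ref{main}.

\subsection{The Wronskian}
We first show that the expansion of $Q\mu$ terminates.

\begin{Proposition}\label{term}
We have $p_n=0$ for all $n\ge1$.
\end{Proposition}

\begin{proof}
Definition \ref{def} is invariant under translations in time, so it suffices to
consider $t=0$. Fix $c_0\in\R$. Choose $0<\epsilon<\alpha_0/2$ so small that $c^2$
varies by less than $\delta/4$ on $[c_0-\epsilon,c_0+\epsilon]$, and choose $J$ as
in Section \ref{sec:heat} inside this interval. Put
\[
\Sigma=\{k:|\Re k-c_0|<\epsilon\},\qquad
I(k)=\Big(\Re k^2-\frac{3\delta}4,\ \Re k^2-\frac\delta4\Big).
\]
For $k\in\Sigma$ we have $I(k)\subset(-\infty,q_*)$, since
$\Re k^2\le(\Re k)^2$. By \eqref{rect}, $f(k):=re^{\theta(k)}$ belongs to
$X(I(k))$.

Let $\Sigma'$ be the interior of the set of $k\in\Sigma$ for which $H\Psi=f(k)$
has a solution $\Psi(k)\in X(I(k))$. The solution is unique by Proposition
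\ref{heat}(b). By \eqref{nu}, $\Sigma'$ contains all $k\in\Sigma$ with $|k|>R$,
and there $\Psi(k)=\nu(k)e^{\theta(k)}$.

Every point of $\Sigma$ is the center of a disc $D\subset\Sigma$ on which the
intervals $I(k)$ contain a common interval $I_0$, and
$f:D\to X(I_0)$ is holomorphic. Suppose that $D$ meets $\Sigma'$. A continuous
functional on $X(I_0)$ which annihilates the range of $H$ vanishes on $f(k)$ for
$k$ in an open subset of $D$, and hence for all $k\in D$. By Proposition
\ref{heat}(c) and the Hahn-Banach theorem, $f(k)$ lies in the range for all
$k\in D$, and $H^{-1}f(k)$ is holomorphic. By Proposition \ref{heat}(a), this
solution belongs to $X(I(k))$. Thus $D\subset\Sigma'$. Since $\Sigma$ is
connected, $\Sigma'=\Sigma$.

We have shown that $\nu(k)$ extends holomorphically to $\Sigma$, with values in
$L^2_{\rm loc}(\R^2)$. Such strips cover the complex plane. The intersection of
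two of them is connected and, if non-empty, meets $|k|>R$, so the extensions
agree. Hence $\nu$ is entire. It vanishes at $k=\infty$, and so $\nu=0$.
\end{proof}

If $N=0$, this gives $u=-2\partial_xw_1=0$. From now on $N\ge1$. The real monic
operator
\[
P=\sum_{j=0}^Np_{-j}\,\partial_x^j
\]
satisfies $Pe^{\theta(k)}=Q\mu e^{\theta(k)}$, and therefore
\begin{equation}\label{inter}
HP=PH_0,\qquad(\partial_t+B)P=P(\partial_t+\partial_x^3).
\end{equation}

\begin{Lemma}\label{wr}
We have $u=2\partial_x^2\ln|\Wr(f_1,\dots,f_N)|$, where $f_1,\dots,f_N$ is a basis
of $\ker P$. Each $f_i$ is a real linear combination, with constant coefficients,
of functions $\partial_k^je^{\theta(k)}$ evaluated at real points $k$.
\end{Lemma}

\begin{proof}
The kernels of $P$ form a real vector bundle of rank $N$ over the $(y,t)$-plane.
By \eqref{inter}, the commuting operators $H_0$ and $\partial_t+\partial_x^3$
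define a flat connection on it. Let $f_1,\dots,f_N$ be a basis of flat sections.
Their Wronskian has no zeros, and its logarithmic derivative in $x$ is
$-p_{1-N}$. Since $u=-2\partial_xp_{1-N}$, the first claim follows.

The function $u(x,-y,t)$ is also a localized solution, with ends
$[-b_s,-a_s]$. Applying \eqref{inter} to it, reflecting $y$ and transposing, we
obtain a differential operator $P^*$ in $x$ with $P^*H=H_0P^*$. Then $P^*P$
commutes with $H_0$. As $x\to+\infty$, it tends to $\tilde Q(\partial_x)$ for a
non-zero polynomial $\tilde Q$ with constant coefficients and real roots. The
leading coefficient of an operator commuting with $H_0$ is independent of $x$.
Applied to $P^*P-\tilde Q(\partial_x)$, this shows that
$P^*P=\tilde Q(\partial_x)$. Thus
\[
\tilde Q(\partial_x)f_i=0,\qquad\partial_yf_i=\partial_x^2f_i,\qquad
\partial_tf_i=-\partial_x^3f_i,
\]
which gives the second claim.
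\end{proof}

\subsection{Removing the line-solitons}
We now set $t=0$ and factorize $P$. Call a function on the plane \emph{tame} if it
and each of its derivatives are bounded on every half-plane $y\ge y_0$. By Lemma
\ref{far}, our pair $(u,P)$ satisfies the hypotheses of the following lemma.

\begin{Lemma}\label{factor}
Let $u$ and the coefficients of a monic operator $P$ of order $N$ be real and
tame, with $H_uP=PH_0$. Suppose that there are $N$ line-solitons with distinct
slopes such that $u-\sum_{s=1}^NU_s$ and its derivatives decay exponentially as
$y\to+\infty$, uniformly in $x$. Then
$P=(\partial_x-W_1)\cdots(\partial_x-W_N)$ with real smooth functions $W_s$ on the
plane.
\end{Lemma}

\begin{proof}
We use induction on $N$. Number the solitons so that $a_1$ is the least of the
$a_s$, and $b_1$ is the largest $b_s$ among those with $a_s=a_1$. For $s\ge2$, put
\[
\lambda_s=\begin{cases}a_1&\text{if }a_s+b_s>a_1+b_1,\\
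b_1&\text{if }a_s+b_s<a_1+b_1.\end{cases}
\]
In the first case $a_1<a_s$, and in the second $b_s<b_1$. Thus
$\lambda_s\notin[a_s,b_s]$, and $g_s=|\lambda_s-\omega_s^*|$ is bounded above and
below. Moreover, $\lambda_s$ is the limit of $\omega_1$ along the crest of $U_s$
as $y\to+\infty$.

Put $\tilde\psi=g_2\cdots g_N/\tau_{[a_1,b_1]}$. By \eqref{one},
$H_u^\dagger\tilde\psi=\varepsilon\tilde\psi$, where
\[
\varepsilon=2\sum_{s\ge2}(\omega_1-\lambda_s)(\ln g_s)_x
-2\sum_{2\le s<s'}(\ln g_s)_x(\ln g_{s'})_x-\Big(u-\sum_sU_s\Big).
\]
This function is tame, and it decays exponentially with its derivatives as
$y\to+\infty$. The equation $H_u^\dagger(\tilde\psi h)=0$ reads
\[
-h_y=h_{xx}+2(\ln\tilde\psi)_xh_x-\varepsilon h.
\]
We solve it for decreasing $y$, starting from $h=1$ at $y=L$. The maximum
principle gives $|\ln h|\le\int_y^\infty\sup_x|\varepsilon|\,dy'$. Letting
$L\to\infty$ and using interior estimates, we obtain a solution such that $\ln h$
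is tame and decays exponentially with its derivatives as $y\to+\infty$. Put
$\psi=\tilde\psi h>0$.

We claim that $P^\dagger\psi=0$. Transposing $H_uP=PH_0$ gives
$H_0^\dagger P^\dagger\psi=0$. With $c=(a_1+b_1)/2$, the function
$\phi=e^{\theta(c)}P^\dagger\psi$ therefore solves
$-\phi_y=\phi_{xx}-2c\phi_x$. On each half-plane $y\ge y_0$,
\[
|\phi|\le Ce^{\theta(c)}/\tau_{[a_1,b_1]}\le C'e^{-(b_1-a_1)^2y/4}.
\]
The maximum principle, applied from $y=+\infty$, gives $\phi=0$.

It follows that $P=(\partial_x-W_1)P'$, where $W_1=-\psi_x/\psi$ and $P'$ is monic
with tame coefficients. Put $u'=u+2\partial_x^2\ln\psi$. Then
$H_{u'}(1/\psi)=0$, which gives the Darboux relation
$H_u(\partial_x-W_1)=(\partial_x-W_1)H_{u'}$. Hence $H_{u'}P'=P'H_0$. Finally,
\[
u'=\Big(u-\sum_sU_s\Big)+2\partial_x^2\ln h
+\sum_{s\ge2}\big(U_s+2\partial_x^2\ln g_s\big).
\]
Each term of the last sum is an $[a_s,b_s]$-soliton, whose phase $\varphi$ is
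shifted by $\ln\frac{\lambda_s-a_s}{\lambda_s-b_s}$. So $(u',P')$ satisfies the
hypotheses with $N-1$ in place of $N$.
\end{proof}

\subsection{Total non-negativity}
Let $V$ be the real span of $f_1,\dots,f_N$. By Lemma \ref{factor} and Rolle's
theorem, we have at $t=0$:
\begin{equation}\label{cheb}
\text{for each $y$, a non-zero $f\in V$ has at most $N-1$ real zeros in $x$.}
\end{equation}
This property excludes essential polynomial factors, and it forces the signs of
the minors.

\begin{proof}[Proof of Theorem \ref{main}]
Let $k_1<\dots<k_M$ be the exponents which occur in $V$, and put
$E_j=e^{\theta(k_j)}$. Let $d_j$ be the highest order of a derivative
$\partial_k^iE_j$ which occurs, and let $\ell_j(f)$ be the coefficient of
$\partial_k^{d_j}E_j$ in $f$. Put $d=\sum d_j$ and
$\epsilon_j=(-1)^{d_1+\dots+d_j}$. Let $V_0\subset\R^M$ be the image of $V$ under
\[
\xi(f)=\big(\epsilon_1\ell_1(f),\dots,\epsilon_M\ell_M(f)\big),
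\]
and let $N_0=\dim V_0$.

Take $f\in V$ with all $\ell_j(f)\ne0$. Set $x=-2k_jy+2w\sqrt{|y|}$ and let
$y\to-\infty$. Then $E_i/E_j$ is exponentially small for $i\ne j$, and
\[
|y|^{-d_j/2}f/E_j\longrightarrow\ell_j(f)\,{\rm H}_{d_j}(w)
\]
locally uniformly in $w$. Here ${\rm H}_n$ is the Hermite polynomial, which has
$n$ simple real zeros and a positive leading coefficient. So for $y\ll0$, $f$ has
at least $d_j$ zeros in a window around $x=2k_j|y|$. It has a further zero between
the windows $j$ and $j+1$ whenever
$(-1)^{d_{j+1}}\ell_j(f)\ell_{j+1}(f)<0$. By \eqref{cheb},
\begin{equation}\label{var}
\var\xi(f)\le N-1-d.
\end{equation}
Such $f$ are dense in $V$ and $\var$ is lower semicontinuous, so \eqref{var} holds
for all $f\in V$.

The space $V_0$ contains a vector with at least $N_0-1$ sign changes, since $N_0$
of its coordinates can be prescribed freely. Hence $N_0+d\le N$. On the other
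hand, $\ker\xi$ has dimension $N-N_0$, and it is contained in the $d$-dimensional
space
\[
V_1={\rm Span}\{\partial_k^iE_j:0\le i<d_j,\ 1\le j\le M\}.
\]
Thus $N_0+d=N$ and $\ker\xi=V_1$. Now \eqref{var} reads $\var\le N_0-1$ on $V_0$,
and $V_0\in{\rm Gr}^+(N_0,M)$ by the theorem of Gantmacher and Krein.

Let $q(k)=\prod_j(k-k_j)^{d_j}$, so that $q(\partial_x)$ annihilates $V_1$. Up to
a constant factor,
\[
\Wr(V)=\Wr(V_1)\,\Wr\big(q(\partial_x)V\big),
\]
and $\Wr(V_1)$ is a pure exponential, which does not contribute to $u$. For
$f\in V$, we have
\[
q(\partial_x)f=\sum_jq^{(d_j)}(k_j)\,\ell_j(f)\,E_j,
\]
and the sign of $q^{(d_j)}(k_j)$ is $(-1)^d\epsilon_j$. The coefficient vectors of
$q(\partial_x)V$ are therefore obtained from $V_0$ by a positive rescaling of the
coordinates. They form the row space of a TNN matrix $A$, and $u=u_A$ for all
$(x,y,t)$ by Lemma \ref{wr}. Passing to an irreducible matrix completes the proof.
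\end{proof}

\section{Classification of localized solutions}\label{sec:CL}

In this section, we draw two consequences of Theorem \ref{main}.

\subsection{The far-field patterns}
For solutions in Wronskian form with generic $k_j$, the following statement is the
classification theorem of \cite{BC,CK,K}. It now holds for every localized
solution.

\begin{Corollary}\label{der}
Let $u\not\equiv0$ be localized. Then the rules
\[
\pi(a_s)=b_s\quad(s\in\E_+),\qquad\pi(b_s)=a_s\quad(s\in\E_-)
\]
define a derangement $\pi$ of the set $\{k_1,\dots,k_M\}$ of Theorem \ref{main}.
Each $k_j$ occurs in exactly two ends.
\end{Corollary}

\begin{proof}
Write $u=u_A$ with $A$ irreducible and TNN. The polynomial
\[
e^{-\theta(k)}\,\frac{\Wr(f_1,\dots,f_N,e^{\theta(k)})}{\tau}
=\sum_I\frac{\tau_I}{\tau}\prod_{i\in I}(k-k_i)
\]
solves the recursion in \eqref{rec}, so it equals $\mu$ times its own limit at
$x=+\infty$. Along a generic ray one basis $I$ dominates, and the polynomial tends
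to $\prod_{i\in I}(k-k_i)$. By Lemma \ref{far}, $I$ changes only when the ray
crosses an end $s$. Crossing it from left to right replaces the index of $a_s$ by
that of $b_s$.

The dominant basis contains $j$ if and only if the $j$-th column of $A$ is
independent of the columns $i$ with $\theta(k_i)>\theta(k_j)$. On the line
$x+2k_jy=0$, $t=0$, the phase $\theta(k_j)$ is the largest for $y<0$ and the least
for $y>0$. By irreducibility, $j\in I$ near the lower ray and $j\notin I$ near the
upper one. Rotate the ray from the lower to the upper position, either way round.
Each difference $\theta(k_i)-\theta(k_j)$ changes sign once, so $j$ leaves $I$
exactly once.

On the left half-circle this happens at an end $[a,k_j]\in\E_-$ or
$[k_j,b]\in\E_+$, which defines $\pi(k_j)$. On the right half-circle it happens at
an end $[k_j,b]\in\E_-$ or $[a,k_j]\in\E_+$, which defines $\pi^{-1}(k_j)$.
\end{proof}

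\subsection{Steady patterns}
For a travelling wave, the hypotheses reduce to the decay of the profile at one
time.

\begin{Corollary}\label{steady}
Let $u=\Phi(x-c_1t,y-c_2t)\not\equiv0$ be a real smooth solution of \eqref{KP}.
Suppose that $\Phi-U_\pm|_{t=0}$ and its derivatives are $O(e^{-\delta|z|})$ for
$\pm y\ge0$, with $\E_\pm$ as in Section \ref{sec:KP}. Then $u=u_A$, where $A$ is
TNN and is a direct sum of blocks with two or three columns. The polynomial
\[
p(k)=c_1k+c_2k^2-k^3
\]
is constant on the wave numbers of each block.
\end{Corollary}

A block with two columns is a line-soliton, and one with three columns is a
Y-shaped soliton.

\begin{proof}
Passing to the limit along an end shows that its profile, moving with velocity
$(c_1,c_2)$, solves \eqref{KP}. It is therefore the line-soliton $U_s$, and
Definition \ref{def}(a) holds. Condition (b) holds as well, since
$v-\sum_{s\in\E_\pm}(a_s+b_s)U_s$ is bounded for $t=0$, $\pm y\ge0$. Thus $u=u_A$
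with $A$ irreducible and TNN.

Put $p_I=\sum_{i\in I}p(k_i)$. The function
\[
(\partial_t+c_1\partial_x+c_2\partial_y)\ln\tau=\sum_Ip_I\,\tau_I/\tau
\]
is bounded and has zero second derivative in $x$. So it equals its limit at
$x=+\infty$, which is a constant $p_\infty$, and
$\sum_I(p_I-p_\infty)\tau_I=0$. Terms with different $p_I$ have different
exponents, and all terms are non-negative. Hence $p_I=p_\infty$ for every basis
$I$. In particular, $p(k_i)=p(k_j)$ whenever two bases differ by the exchange of
$i$ and $j$. So $p$ is constant on each indecomposable block of $A$, and a cubic
takes a given value at most three times.
\end{proof}

\section{Shallow water waves: The regular reflection}\label{sec:SWW}

In this last section, we return to the problem of Miles \cite{Mi}. A line-soliton
of amplitude $A_0$ meets a wall at $y=0$ with an angle $0<\Psi_0<\pi/2$. Together
with its mirror image, a regular reflection is an X-shaped wave. Its ends in both
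half-planes are of the types $[a,b]$ and $[-b,-a]$, where
\[
a=\sqrt{A_0/2}\,(\kappa-1),\qquad b=\sqrt{A_0/2}\,(\kappa+1),\qquad
\kappa=\frac{\tan\Psi_0}{\sqrt{2A_0}}.
\]
For $\kappa>1$, the O-type solution of \cite[Section 6.1]{K} is a steady wave of
this kind. For $\kappa<1$ its formula is singular, which by itself does not
exclude a different steady solution. We can now exclude one.

\begin{Corollary}
A steady localized solution with these four ends, with arbitrary phase shifts,
exists if and only if $\kappa>1$. It is then an O-type solution. For $\kappa=1$
there is no localized solution with these ends, steady or not.
\end{Corollary}

\begin{proof}
If $\kappa=1$, the wave number $0$ occurs in four ends, contrary to Corollary
\ref{der}. If $\kappa\ne1$, then $M=4$. The two wave numbers of an end lie in the
same block, so by Corollary \ref{steady} the blocks are $\{a,b\}$ and
$\{-b,-a\}$.

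For $\kappa<1$ we have $-b<a<-a<b$. Then $\Delta_{13}=\Delta_{24}=0$, and the
other four minors are positive. This contradicts the Pl\"ucker relation
$\Delta_{13}\Delta_{24}=\Delta_{12}\Delta_{34}+\Delta_{14}\Delta_{23}$.

For $\kappa>1$ the blocks are $\{k_1,k_2\}$ and $\{k_3,k_4\}$, which is the
O-type. This solution travels with $c_1=a^2+ab+b^2$ and $c_2=0$, and it is
localized by Example \ref{converse}.
\end{proof}

\begin{Remark}
Localization for all time was used in Proposition \ref{conv}, and exponential
decay was needed for the analytic continuation. We do not know whether a finite
time interval would suffice, and we make no claim under weaker decay. We have not
treated parallel ends in the same half-plane, for which the far field would
contain KdV multi-solitons.
\end{Remark}

\begin{thebibliography}{99}
\bibitem{ACMPT} F. Alegr\'ia, G. Chen, C. Mu\~noz, F. Poblete and B. Tardy,
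On uniqueness of KP soliton structures, arXiv:2405.07125.
\bibitem{BC} G. Biondini and S. Chakravarty, Soliton solutions of the
Kadomtsev-Petviashvili II equation, J. Math. Phys. 47 (2006) 033514.
\bibitem{BPP} M. Boiti, F. Pempinelli and A. K. Pogrebkov, Extended resolvent of
heat operator with multisoliton potential, arXiv:1203.4665.
\bibitem{dBM} A. de Bouard and Y. Martel, Non existence of $L^2$-compact solutions
of the Kadomtsev-Petviashvili II equation, Math. Ann. 328 (2004) 525--544.
\bibitem{CK} S. Chakravarty and Y. Kodama, Soliton solutions of the KP equation
and application to shallow water waves, Stud. Appl. Math. 123 (2009) 83--151.
\bibitem{Ch} X. Chen, Scattering for the KP-II equation, arXiv:2610.13753.
\bibitem{Fr} X. Friederich, Non dispersive solutions of the generalized KdV
equations are typically multi-solitons, arXiv:2007.01577.
\bibitem{GK} F. R. Gantmacher and M. G. Krein, \emph{Oscillation matrices and
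kernels and small vibrations of mechanical systems}, AMS Chelsea, 2002.
\bibitem{Kp} S. N. Karp, Sign variation, the Grassmannian, and total positivity,
J. Combin. Theory Ser. A 145 (2017) 308--339.
\bibitem{Ka} T. Kato, On the Cauchy problem for the (generalized) Korteweg-de
Vries equation, Adv. Math. Suppl. Stud. 8 (1983) 93--128.
\bibitem{K} Y. Kodama, KP solitons in shallow water, J. Phys. A 43 (2010) 434004,
arXiv:1004.4607.
\bibitem{KW1} Y. Kodama and L. Williams, The Deodhar decomposition of the
Grassmannian and the regularity of KP solitons, Adv. Math. 244 (2013) 979--1032.
\bibitem{KW2} Y. Kodama and L. Williams, KP solitons and total positivity for the
Grassmannian, Invent. Math. 198 (2014) 637--699.
\bibitem{LM} J.-L. Lions and B. Malgrange, Sur l'unicit\'e r\'etrograde dans les
probl\`emes mixtes paraboliques, Math. Scand. 8 (1960) 277--286.
\bibitem{LWY} Y. Liu, J. Wei and W. Yang, Uniqueness of lump solutions of KP-I
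equation, arXiv:2309.01048.
\bibitem{MM} Y. Martel and F. Merle, A Liouville theorem for the critical
generalized Korteweg-de Vries equation, J. Math. Pures Appl. 79 (2000) 339--425.
\bibitem{Mi} J. W. Miles, Resonantly interacting solitary waves, J. Fluid Mech. 79
(1977) 171--179.
\bibitem{Miz1} T. Mizumachi, Stability of line solitons for the KP-II equation in
$\R^2$, Mem. Amer. Math. Soc. 238 (2015), no. 1125.
\bibitem{Miz2} T. Mizumachi, Spectral stability of resonant Y-solitons for the
KP-II equation, arXiv:2610.16378.
\bibitem{Po} L. Pompili, On the B\"acklund transform and the stability of the line
soliton of the KP-II equation on $\R^2$, arXiv:2412.12530.
\bibitem{SW} G. Segal and G. Wilson, Loop groups and equations of KdV type, Publ.
Math. IH\'ES 61 (1985) 5--65.
\bibitem{Wu} D. Wu, The direct scattering problem for perturbed
Kadomtsev-Petviashvili multi line solitons, arXiv:2104.05210.
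\end{thebibliography}

\end{document}
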